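# On the rank of $J(q)$

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $q$ be prime and let $J(q)$ be the Jacobian of the modular curve $X(q)$. We prove unconditionally that

$$\operatorname{rank}_a J(q)\ll \frac{\dim J(q)}{(\log q)^{1/40}}.$$

Thus the average analytic rank tends to its conjectured value $0$, and 100% of the weight 2 newforms occurring on $\Gamma(q)$ have a non-zero central value. We prove the corresponding statements for $J_0(q)$ and $J_1(q)$ over $\mathbf Q(\zeta_q)$. The proof shows that Galois conjugate central values are almost uncorrelated. It uses no information about Hecke fields.

## 1 Introduction

In a natural family of $L$-functions, almost every member should vanish at the central point to the least order that its functional equation allows. For the newforms of weight 2 on $\Gamma_0(q)$, this is Brumer's conjecture [Br] that $\operatorname{rank}_aJ_0(q)\sim\frac12\dim J_0(q)$, where $\operatorname{rank}_a$ is the analytic rank. For a family whose members are mostly not self-dual, it says that the average rank tends to $0$.

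Kowalski and Michel [KM] proved $\operatorname{rank}_aJ_0(q)\ll\dim J_0(q)$ without the Riemann hypothesis. The constant was later brought down to $1.1891$ [KMV], and large ranks were shown to be exponentially rare [HBM]. Positive proportions of non-vanishing are known in many related families:

- twists of the forms of level $q$ by fixed characters [MV];
- twists of a fixed form by the characters modulo $q$ [BFKMMS];
- forms of odd weight $k\ge5$ on $\Gamma_1(q)$, where Zhou [Zh] reaches the harmonic proportion $1/2$.

These methods do not reach density one, and neither does the explicit formula under the Riemann hypothesis [ILS].

Density one is known in some families of twists of a *fixed* form. For quadratic twists of an elliptic curve, it follows from Smith's work on Selmer groups [Sm] and recently announced converse theorems [OA, BT]. Closer to our subject is Rohrlich's method [Ro] of averaging over the Galois conjugates of a character. Chinta carried it over to prime conductors [Ch].

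**Theorem 1.1 (Chinta)** *For a fixed elliptic curve $E/\mathbf Q$ and $q$ prime, $\operatorname{rank}_a(E/\mathbf Q(\zeta_q))\ll_{E,\epsilon}q^{7/8+\epsilon}$.*

This method averages over automorphisms that fix the form. When the level is as large as the modulus, the Hecke field may contain the values of the character, and there is then nothing to average over. We remove this obstacle.

The group $\Gamma(q)$ is conjugate to $\Gamma_0(q^2)\cap\Gamma_1(q)$, which gives $X(q)$ a model over $\mathbf Q$. Its Jacobian $J(q)$ has dimension $\sim q^3/24$. Our main result is the following.

**Theorem 1.2** *For $q$ prime,*

$$\operatorname{rank}_a(J(q)/\mathbf Q)\ll \dim J(q)\,(\log q)^{-1/40}.\tag{1}$$

*Moreover, if $J$ is any of $J_0(q)$, $J_1(q)$, $J(q)$, then*

$$\operatorname{rank}_a(J/\mathbf Q(\zeta_q))\ll [\mathbf Q(\zeta_q):\mathbf Q]\,\dim J\,(\log q)^{-1/40}.\tag{2}$$

*The implied constants are absolute.*

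The analogue of the theorem of [KM] would have $1$ in place of $(\log q)^{-1/40}$. To our knowledge, a factor tending to $0$ was not known in any of these cases, even under the Riemann hypothesis.

Let $\mathcal F$ be the set of newforms of weight 2 and level $q$ or $q^2$ whose nebentypus has conductor dividing $q$. Normalize $L(f,s)$ so that its centre is $1/2$, and let $r(f)$ be its order of vanishing there. By Eichler–Shimura theory,

$$L(J(q),s)=\prod_{f\in\mathcal F}L(f,s)^{m_f},\tag{3}$$

where $m_f=2$ in level $q$ and $m_f=1$ in level $q^2$. Kato proved that the abelian variety attached to $f$ has finitely many rational points if $L(f,1/2)\ne0$ [Ka, Cor. 14.3]. Hence (1) has the following consequence.

**Corollary 1.3** *We have $L(f,1/2)\neq0$ for all $f\in\mathcal F$ outside a proportion $O((\log q)^{-1/40})$. The variety $J(q)$ has a quotient over $\mathbf Q$ of dimension $(1-o(1))\dim J(q)$ whose Mordell–Weil group is finite.*

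The non-vanishing comes from an asymptotic formula on almost every Galois orbit, although we know almost nothing about these orbits.

**Theorem 1.4** *Let $L^\natural(f)$ be the mean of $L(f^\sigma,1/2)$ over the Galois conjugates $f^\sigma$ of $f$. Then*

$$\frac1{|\mathcal F|}\sum_{f\in\mathcal F}|L^\natural(f)-1|^2\ll(\log q)^{-1/40}.$$

Here is the idea. An automorphism sends $f\otimes\chi$ to $f'\otimes\chi^a$, where we can choose $a$ but cannot control $f'$. We therefore compare the functions $\chi\mapsto L(f'\otimes\chi^a,1/2)$ and $\chi\mapsto L(f''\otimes\chi^b,1/2)$ for an *arbitrary* matching between $f'$ and $f''$. Both are sums of length about $q$. For terms $n$ a little smaller than $q$, Cauchy's inequality removes $f'$ and a large sieve over $f''$ gives a saving. For $n$ of size $q$, we gain because $|\lambda_f(n)|$ is usually small.

Averages involving $\chi^a$ and $\chi^b$ were studied by Fouvry, Kowalski and Michel [FKM] for Dirichlet $L$-functions. The saving from absolute values goes back to Elliott, Moreno and Shahidi [EMS], and we combine it with a sieve as Holowinsky does [Ho].

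The average over $\chi$ is essential, so we do not prove Brumer's conjecture for $J_0(q)$ over $\mathbf Q$. Nor do we bound the Mordell–Weil rank of the small factor of $J(q)$ left out in Corollary 1.3.

Throughout, $q$ is a large prime, $\mathcal L=\log q$, and $\epsilon>0$ is arbitrarily small. We write $A\lesssim B$ for $A\ll B(\log\log q)^{O(1)}$. Implied constants depend at most on $\epsilon$.

## 2 Normalizations and preliminary lemmas

For $f\in\mathcal F$ with nebentypus $\psi_f$, write $f(z)=\sum\lambda_f(n)n^{1/2}e(nz)$. Then $|\lambda_f(n)|\le\tau(n)$, and $\lambda_f(n)=\psi_f(n)\overline{\lambda_f(n)}$ for $q\nmid n$.

Let $\mathcal X$ be the group of characters modulo $q$, all taken to vanish on multiples of $q$, and let $\mathbf E_\chi$ be the mean over $\mathcal X$. We denote by $f\otimes\chi\in\mathcal F$ the newform with coefficients $\lambda_f(n)\chi(n)$ for $q\nmid n$. If it has level $q^2$, its coefficient at $q$ is zero, so this formula holds for all $n$.

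A form $g\in\mathcal F$ of level $q^2$ satisfies

$$g\Big(\frac{-1}{q^2z}\Big)=-\varepsilon(g)\,q^2z^2\,\bar g(z),\tag{4}$$

where $\bar g$ has the conjugate coefficients and $\varepsilon(g)$ is the root number. Cutting the Mellin integral of $g$ at $1/(qY)$ gives, for $Y>0$ and $|s-\frac12|\le\frac14$,

$$L(g,s)=\sum_n\frac{\lambda_g(n)}{n^s}W_s\Big(\frac n{qY}\Big)+\varepsilon(g)\gamma(s)q^{1-2s}\sum_n\frac{\overline{\lambda_g(n)}}{n^{1-s}}W_{1-s}\Big(\frac{nY}q\Big).\tag{5}$$

Here

$$W_s(y)=\frac{\Gamma(s+\frac12,2\pi y)}{\Gamma(s+\frac12)}\ll e^{-y},\qquad \gamma(s)=(2\pi)^{2s-1}\frac{\Gamma(\frac32-s)}{\Gamma(\frac12+s)}.$$

In particular $W_{1/2}(y)=e^{-2\pi y}$ and $\gamma(1/2)=1$.

The group $\mathrm{Gal}(\overline{\mathbf Q}/\mathbf Q)$ acts on $\mathcal F$ through the coefficients $\lambda_f(n)n^{1/2}$, and $(f\otimes\chi)^\sigma=f^\sigma\otimes\chi^\sigma$. By Shimura's theorem [Sh, Thm. 1],

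$$L(f,1/2)=0\iff L(f^\sigma,1/2)=0.\tag{6}$$

We also use a standard mean value bound [HT, Thm. 01]. If $h\ge0$ is multiplicative, with $h(p)\ll1$ and $h(p^j)\ll p^{j/3}$, then

$$\sum_{n\le x}h(n)\ll x\exp\Big(\sum_{p\le x}\frac{h(p)-1}p\Big).\tag{7}$$

### 2.1 Packets and root numbers

The local component $\pi_{f,q}$ of $f\in\mathcal F$ has conductor exponent at most 2 and a tame central character. It is therefore a tame twist of the Steinberg representation, a principal series induced from two tame characters, or a supercuspidal representation of depth zero (see [BH]). So every $f\in\mathcal F$ is a twist of a member of one of these Galois-stable sets:

- $\mathcal B_0$, the forms of level $q$ with trivial nebentypus;
- $\mathcal B_1$, the forms of level $q$ with non-trivial nebentypus;
- $\mathcal B_2$, the forms that are supercuspidal at $q$.

The set $\mathcal B_2$ is stable under twisting, and $|\mathcal B_i|\le q^{1+i}$.

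We divide $\mathcal B_i$ into *packets*. For $i=0,1$, a packet consists of the forms with a given nebentypus. For $i=2$, it consists of the forms with a given $\pi_{f,q}$. The nebentypus is constant on a packet in every case.

There are at most $q^i$ packets in $\mathcal B_i$. For $i=2$ this holds because the central character is trivial at $q$, so that $\pi_{f,q}$ is determined by a cuspidal representation of $\mathrm{GL}_2(\mathbf F_q)$. The Galois group permutes the packets, since $\pi_{f^\sigma,q}$ is the $\sigma$-conjugate of $\pi_{f,q}$ [Wa].

**Lemma 2.1** *To each packet $C$ one can attach an algebra $E$, equal to $\mathbf F_q\times\mathbf F_q$ or $\mathbf F_{q^2}$, and a character $\theta$ of $E^\times$, with the following property. Put*

$$G_C(\chi)=\frac1q\sum_{x\in E^\times}\theta(x)\chi(\mathrm Nx)\,e\Big(\frac{\operatorname{Tr}x}q\Big).$$

*For each $f\in C$ there is $c_f$ of modulus $1$ such that $\varepsilon(f\otimes\chi)=c_fG_C(\chi)$ whenever $f\otimes\chi$ has level $q^2$. This condition excludes at most two characters. Moreover $|G_C(\chi)|\le1$ for every $\chi$, and for $i=2$ the number $c_f$ depends only on $C$.*

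*Proof.* The local root numbers away from $q$ depend neither on $f$ nor on $\chi$. The component at $q$ of the idele class character attached to $\chi$ is trivial on $q$. We now apply the formula expressing a tame local constant as a Gauss sum [De1].

For $i=0,1$, the twist has level $q^2$ unless $\chi\in\{1,\bar\psi_f\}$. Up to a factor independent of $\chi$, its local constant is then $1/q$ times the product of the Gauss sums of $\chi\psi_f$ and $\chi$. Take $E=\mathbf F_q\times\mathbf F_q$ and $\theta(x_1,x_2)=\psi_f(x_1)$.

For $i=2$, all twists have level $q^2$. The parameter of $\pi_{f,q}$ is induced from a tame character of the unramified quadratic extension of $\mathbf Q_q$, and twisting multiplies this character by a character of the norm. Inductivity of local constants gives the formula with $E=\mathbf F_{q^2}$.

The bound $|G_C|\le1$ is the usual bound for Gauss sums. ∎

### 2.2 The large sieve in a packet

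For $g$ in the linear span of a packet, put

$$R(g,X)=\sum_n|\lambda_g(n)|^2e^{-n/X},\qquad \nu(g)=\lim_{X\to\infty}R(g,X)/X.$$

By Rankin–Selberg theory, $\nu$ is a positive multiple of the square of the Petersson norm. Distinct newforms are therefore orthogonal for $\nu$. The next inequality is of the type proved in [DFI]. We need it with $q+X$ on the right even for packets of level $q^2$.

**Lemma 2.2** *For every packet $C$, every $X\ge1$ and all complex $\beta_n$,*

$$\sum_{f\in C}\frac1{\nu(f)}\Big|\sum_{n\le X}\beta_n\lambda_f(n)\Big|^2\ll(q+X)\sum_{n\le X}|\beta_n|^2.\tag{8}$$

*Moreover*

$$\nu(f)\ll1+\exp\Big(\sum_{p\le q}\frac{|\lambda_f(p)|^2-1}p\Big)\ll\mathcal L^3.\tag{9}$$

*Proof.* By duality, (8) follows once we show that $R(g,X)\ll(q+X)\nu(g)$ for every $g=\sum_{f\in C}x_ff$.

If $i\le1$, put $w=1$, $\Gamma=\Gamma_0(q)$ and $\Phi(z)=y^2|g(z)|^2$. If $i=2$, put $w=q$, $\Gamma=\mathrm{SL}_2(\mathbf Z)$, $g_\chi=\sum x_f\,f\otimes\chi$ and

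$$\Phi(z)=\frac{y^2}{q^2}\,\mathbf E_\chi\Big|g_\chi\Big(\frac zq\Big)\Big|^2=\frac{y^2}{q^2}\sum_{r\in\mathbf F_q^\times}\Big|\sum_{n\equiv r}\lambda_g(n)n^{1/2}e\Big(\frac{nz}q\Big)\Big|^2.$$

In both cases $\Phi$ is $\Gamma$-invariant. For $i=2$, the second expression shows invariance under $z\mapsto z+1$. Since $\varepsilon(f\otimes\chi)$ and $\psi=\psi_f$ are constant on $C$, the transformation (4) sends $g_\chi$ to a unimodular multiple of $g_{\overline{\psi\chi}}$. So the first expression is invariant under $z\mapsto-1/z$.

With $y_0=w/(4\pi X)$ and $d\mu=y^{-2}dx\,dy$, Parseval's formula gives

$$R(g,X)=4\pi w\int_{y_0}^\infty\!\!\int_0^1\Phi\,d\mu=4\pi w\int_{\Gamma\backslash\mathbf H}\Phi(z)\,\mathcal N(z,y_0)\,d\mu,$$

where $\mathcal N(z,y_0)$ counts the $\gamma\in\Gamma_\infty\backslash\Gamma$ with $\operatorname{Im}\gamma z>y_0$. The least positive lower left entry in $\Gamma$ is $q/w$. Hence [Iw, Lemma 2.10] gives

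$$\mathcal N(z,y_0)\le1+\frac{10w}{qy_0}\ll1+\frac Xq.$$

Also $y_0\mathcal N(z,y_0)\to1/\mathrm{vol}(\Gamma\backslash\mathbf H)\asymp w/q$ as $y_0\to0$. Letting $X\to\infty$ shows that $w\int_{\Gamma\backslash\mathbf H}\Phi\,d\mu\asymp q\,\nu(g)$. The required bound follows.

Up to a factor at $q$, the series $\sum|\lambda_f(n)|^2n^{-s}$ is $\zeta(s)L(\mathrm{Ad}f,s)/\zeta(2s)$. Shifting a contour to $\operatorname{Re}s=3/4$ and using the convexity bound, we get $\nu(f)=q^{-A}R(f,q^A)+O(1)$ for a large absolute constant $A$. Now (7) gives (9). ∎

### 2.3 Regular forms

Call $f\in\mathcal B_i$ *regular* if

$$\Big|\sum_{\mathcal L^{100}<p\le x}\frac{\bar\psi_f(p)^j\lambda_f(p^{2j})}p\Big|\le1$$

for $j=1,2$ and for every power of two $x\le q^{1/4}$.

**Lemma 2.3** *All but $O(q^{1+i}\mathcal L^{-96})$ forms in $\mathcal B_i$ are regular. If $f$ is regular and $2\le x\le q^2$, then*

$$\nu(f)\lesssim1,\qquad\sum_{n\le x}|\lambda_f(n)|^2\lesssim x,\qquad\exp\Big(\sum_{p\le x}\frac{|\lambda_f(p)|^{4/3}-1}p\Big)\lesssim(\log x)^{-1/19}.\tag{10}$$

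*Proof.* By (8) and (9), each of the $O(\mathcal L)$ conditions fails for $O(q\mathcal L^{-97})$ forms in a packet. This proves the first claim.

Put $u_p=|\lambda_f(p)|^2-1\in[-1,3]$. For $p\ne q$ the Hecke relations give

$$u_p=\bar\psi_f(p)\lambda_f(p^2),\qquad u_p^2=1+u_p+\bar\psi_f(p)^2\lambda_f(p^4).$$

For regular $f$, the sums $\sum_{p\le x}u_p/p$ and $\sum_{p\le x}(u_p^2-1)/p$ are therefore $O(\log\log\log q)$. The first two bounds in (10) follow from (9) and (7). The third follows from

$$(1+u)^{2/3}\le1+\tfrac23u-\tfrac1{19}u^2\qquad(-1\le u\le3).$$

To check this inequality, note that $\big(1+\frac23u-(1+u)^{2/3}\big)/u^2$ is decreasing, by Taylor's formula with integral remainder. Its value at $u=3$ is $(3-4^{2/3})/9>1/19$. ∎

### 2.4 Exponential sums

Let $\mathcal A$ be the set of primes up to $\mathcal L^7$ that do not divide $q-1$. Then $|\mathcal A|\ge\mathcal L^6$. In the rest of this section, $a$ and $b$ are distinct elements of $\mathcal A$.

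**Lemma 2.4** *For $t\in\mathbf F_q^\times$ and $0<U_1,U_2\le2q\mathcal L$,*

$$\#\{n\le U_1,\ m\le U_2:\ q\nmid nm,\ n^a\equiv tm^b \bmod q\}=\frac{U_1U_2}q+O(q^{1/2}\mathcal L^9).$$

*Proof.* Let $t_1^a=t$. The solutions modulo $q$ are $(t_1x^b,x^a)$ with $x\in\mathbf F_q^\times$. Detect the two intervals with additive characters. The zero frequency gives $U_1U_2/q+O(\mathcal L^2)$. At any other frequency $(h,k)$, Weil's bound gives

$$\sum_{x\in\mathbf F_q^\times}e\Big(\frac{ht_1x^b+kx^a}q\Big)\ll\mathcal L^7q^{1/2}.$$

The Fourier coefficients of each interval have $\ell^1$-norm $O(\mathcal L)$. ∎

For packets $C,C'$ and $t\in\mathbf F_q^\times$, put

$$K_{C,C'}(t)=\mathbf E_\chi\,G_C(\chi^a)\overline{G_{C'}(\chi^b)}\,\bar\chi(t).$$

**Lemma 2.5** *We have $\sum_t|K_{C,C'}(t)|^2\le1$ and $K_{C,C'}(t)\ll\mathcal L^7q^{-1/2}$.*

*Proof.* The first bound is Parseval's formula. For the second, put $\mathrm{Kl}_C(u)=\sum_{\mathrm Nx=u}\theta(x)e(\operatorname{Tr}x/q)$. With $t_1^a=t$, orthogonality gives

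$$K_{C,C'}(t)=q^{-2}\sum_{x\in\mathbf F_q^\times}\mathrm{Kl}_C(t_1x^b)\overline{\mathrm{Kl}_{C'}(x^a)}.$$

Up to sign, $\mathrm{Kl}_C$ and $\overline{\mathrm{Kl}_{C'}}$ are the trace functions of Kloosterman sheaves on $\mathbf G_m$. These sheaves are lisse of rank 2, pure of weight 1 and tame at $0$, and both their breaks at $\infty$ equal $1/2$. See [Kz, Thm. 4.1.1], and [Kz, §8.8] for $E=\mathbf F_{q^2}$.

As $a,b<q$, the two pullbacks have breaks $b/2$ and $a/2$ at $\infty$, and these are different. Their tensor product is thus of rank 4 and weight 2, tame at $0$, with all breaks at $\infty$ equal to $\max(a,b)/2$. Its only non-zero compactly supported cohomology group is $H^1_c$, of dimension $2\max(a,b)$. By Deligne's theorem [De2], the sum over $x$ has modulus at most $2\max(a,b)q^{3/2}$. ∎

### 2.5 A sieve bound

**Lemma 2.6** *Let $f,f'$ be regular and $q\le U\le2q\mathcal L$. Let $\mathcal P$ be the set of pairs $n,m\le U$ with $q\nmid nm$ and $n^a\equiv m^b \bmod q$. Then*

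$$\sum_{(n,m)\in\mathcal P}|\lambda_f(n)\lambda_{f'}(m)|\lesssim\frac{U^2}q\,\mathcal L^{-3/38}.$$

*Proof.* Put

$$Q=U^2/q,\qquad z=q^{1/(\log\mathcal L)^2},\qquad\eta=1/\log z,\qquad D=q^{1/10}.$$

Then $D^{-\eta}$ is smaller than any fixed power of $1/\mathcal L$. Write $n=n^\flat n^\sharp$, where $n^\flat$ is the part of $n$ made of primes $\le z$.

Each integer occurs at most $2U/q$ times as either coordinate of a pair in $\mathcal P$. So (7) gives

$$\sum_{\mathcal P}\tau(n^\sharp)^8\lesssim Q,\qquad\sum_{\mathcal P}\tau(n)^6(n^\flat)^\eta\ll Q\mathcal L^{O(1)},\tag{11}$$

and the same bounds hold with $m$ in place of $n$.

Put $h(n)=|\lambda_f(n^\flat)|^{4/3}$ and $h'(m)=|\lambda_{f'}(m^\flat)|^{4/3}$. We have $|\lambda_f(n)|\le h(n)^{3/4}\tau(n^\sharp)$, and likewise for $f'$. By Hölder's inequality with exponents $(\frac43,8,8)$, it is enough to prove

$$\sum_{\mathcal P}h(n)h'(m)\lesssim Q\mathcal L^{-2/19}.\tag{12}$$

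Write $h=1*k$. The function $k$ is multiplicative, is supported on integers with no prime factor above $z$, and satisfies $|k|\le\tau^2$. Let $h_D(n)=\sum_{d\mid n,\,d\le D}k(d)$, and define $k'$ and $h'_D$ in the same way.

Both $h$ and $h_D$ are bounded by $\tau^3$, and they agree at $n$ unless $n^\flat>D$. By Cauchy's inequality and (11), replacing $h,h'$ by $h_D,h'_D$ in (12) costs $O(Q\mathcal L^{O(1)}D^{-\eta/2})$, which is negligible.

By Lemma 2.4, the number of pairs in $\mathcal P$ with $d\mid n$ and $d'\mid m$ is $Q/(dd')+O(q^{1/2}\mathcal L^9)$ for $d,d'\le D$. Hence

$$\sum_{\mathcal P}h_D(n)h'_D(m)=Q\sum_{d\le D}\frac{k(d)}d\sum_{d'\le D}\frac{k'(d')}{d'}+O(q^{3/4}).$$

The error term is negligible because $Q\ge q$. Both sums may be completed, since

$$\sum_{d>D}\frac{|k(d)|}d\le D^{-\eta}\sum_d|k(d)|d^{\eta-1}\ll D^{-\eta}\mathcal L^{O(1)}.$$

Finally, by (10),

$$\sum_d\frac{k(d)}d=\prod_{p\le z}\Big(1+\frac{h(p)-1}p+O(p^{-2})\Big)\lesssim\mathcal L^{-1/19},$$

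and the same holds for $k'$. This proves (12). ∎

## 3 Averages of central values over Galois orbits

Fix $i\in\{0,1,2\}$ and put $\mathbf E_f=q^{-1-i}\sum_{f\in\mathcal B_i}$. We give $\Omega=\mathcal B_i\times\mathcal X$ the measure $\mathbf E_f\mathbf E_\chi$. It has mass at most 1 and is invariant under the action $\sigma(f,\chi)=(f^\sigma,\chi^\sigma)$.

Let $\Pi$ be the operator that averages a function over each Galois orbit. It is the orthogonal projection of $L^2(\Omega)$ onto the invariant functions. Put $V(f,\chi)=L(f\otimes\chi,1/2)$, so that $\Pi V(f,\chi)=L^\natural(f\otimes\chi)$.

**Proposition 3.1** *We have $\|\Pi V-1\|^2\lesssim\mathcal L^{-1/38}$.*

For each $a$ coprime to $q-1$, choose an automorphism $\sigma_a$ that raises the $(q-1)$-th roots of unity to the power $a$. Write $\sigma_a(f,\chi)=(f_a,\chi^a)$. All we shall use about $f\mapsto f_a$ is that it is a bijection of $\mathcal B_i$ which permutes the packets.

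### 3.1 Dyadic pieces

Let $X\in\{\frac12,1,2,4,\dots\}$, and let $w(n)$ be weights with $|w(n)|\le1$ that are independent of $(f,\chi)$. Put $\alpha_f(n)=w(n)\lambda_f(n)n^{-1/2}$ if $X<n\le2X$ and $q\nmid n$, and $\alpha_f(n)=0$ otherwise. For $f$ in the packet $C$, define

$$S_X(f,\chi)=\sum_n\alpha_f(n)\chi(n),\qquad T_X(f,\chi)=c_fG_C(\chi)\overline{S_X(f,\chi)}.$$

Orthogonality of characters gives

$$\mathbf E_\chi|T_X|^2\le\mathbf E_\chi|S_X|^2\le\Big(1+\frac Xq\Big)\sum_n|\alpha_f(n)|^2\ll\Big(1+\frac Xq\Big)(\log4X)^3.\tag{13}$$

**Lemma 3.2** *The following bounds hold uniformly in the weights.*

1. *If $1\le X\le q^{3/5}$, then $\|\Pi S_X\|^2\ll X^{-1/10}\mathcal L^{-1/8}$.*
2. *If $F=T_X$ with $X\le q/4$, or $F=S_X$ with $q^{3/5}<X\le q/4$, then $\|\Pi F\|^2\lesssim(X/q)^{1/2}+\mathcal L^{-5}$.*
3. *If $X\le q\mathcal L$, then $\|\Pi S_X\|^2\lesssim(q/X+X/q)\mathcal L^{-3/38}+\mathcal L^{-5}$.*

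### 3.2 Treatment of the short sums

We prove part 1. Put $u=\Pi S_X$ and $\hat u_f(n)=\mathbf E_\chi u(f,\chi)\bar\chi(n)$. Since $u$ is invariant, $\hat u_{f_a}(n)=\hat u_f(n^a)$ for every $a$ coprime to $q-1$. Therefore $\mathbf E_f|\hat u_f(n)|^2$ depends only on the order $d$ of $n$ in $\mathbf F_q^\times$. Call it $\omega_d$. Parseval's formula reads

$$\sum_{d\mid q-1}\varphi(d)\omega_d=\|u\|^2.$$

Let $N_d$ be the number of $n\in(X,2X]$ of order $d$. Then

$$\|u\|^2=\langle S_X,u\rangle=\mathbf E_f\sum_n\alpha_f(n)\overline{\hat u_f(n)}\ll X^{-1/2+\epsilon}\sum_dN_d\,\omega_d^{1/2},$$

and Cauchy's inequality gives

$$\|u\|^2\ll X^{-1+\epsilon}\sum_{d\mid q-1}\frac{N_d^2}{\varphi(d)}.\tag{14}$$

A product of three integers counted by $N_d$ is at most $8X^3$ and lies in one of $d$ classes modulo $q$. Each value of the product arises $O(X^\epsilon)$ times. So

$$N_d^3\ll d\,(1+X^3/q)\,X^\epsilon.$$

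If $q^{1/3}<X\le q^{3/5}$, then (14) gives $\|u\|^2\ll Xq^{-2/3+\epsilon}\ll q^{-1/15+\epsilon}$. This suffices, because $X^{-1/10}\ge q^{-3/50}$.

If $X\le q^{1/3}$, then $N_d^2/\varphi(d)\ll X^\epsilon d^{-1/4}$. At most $X$ values of $d$ occur. Each is at least $\mathcal L/\log2X$, since $n\ge2$ and $n^d\equiv1$ force $n^d>q$. Hence

$$\|u\|^2\ll X^{-1+\epsilon}\mathcal L^{-1/8}\sum_{j\le X}j^{-1/8}\ll X^{-1/8+\epsilon}\mathcal L^{-1/8}.$$

This proves part 1.

### 3.3 Correlation of two conjugates

We prove parts 2 and 3. Let $F$ be $S_X$ or $T_X$, with $X\le q\mathcal L$. First replace $\alpha_f$ by $0$ whenever $f$ is not regular. By (13) and Lemma 2.3, this changes $F$ by a function of squared norm $O(\mathcal L^{-92})$. After the change, (10) gives $\sum_n|\alpha_f(n)|^2\lesssim1$ for all $f$, and so $\|F\|^2\lesssim\mathcal L$.

Since $\Pi(F\circ\sigma_a)=\Pi F$, we have

$$\|\Pi F\|^2\le\Big\|\frac1{|\mathcal A|}\sum_{a\in\mathcal A}F\circ\sigma_a\Big\|^2\lesssim\mathcal L^{-5}+\max_{\substack{a,b\in\mathcal A\\a\ne b}}I_{a,b},\tag{15}$$

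where $I_{a,b}=|\langle F\circ\sigma_a,F\circ\sigma_b\rangle|$. Carrying out the average over $\chi$ gives

$$I_{a,b}\le\mathbf E_f\Big|\sum_{n,m}\overline{\alpha_{f_a}(n)}\,\alpha_{f_b}(m)\,K(n^am^{-b})\Big|.\tag{16}$$

For $F=S_X$, the kernel $K$ is the indicator function of $1\in\mathbf F_q^\times$. For $F=T_X$, it is $K_{C,C'}$, where $C$ and $C'$ are the packets of $f_a$ and $f_b$. In both cases $\sum_t|K(t)|^2\le1$. Also, $K$ depends on $f$ only through the packet of $f_b$, because that packet determines the packet of $f_a$.

For part 3, apply Lemma 2.6 to (16) with $U=\max(q,2X)$. This gives

$$I_{a,b}\lesssim\frac{U^2}{qX}\mathcal L^{-3/38}\ll\Big(\frac qX+\frac Xq\Big)\mathcal L^{-3/38},$$

as required.

For part 2, we remove $f_a$ by Cauchy's inequality and take $g=f_b$ as the new variable:

$$I_{a,b}^2\lesssim\sum_{X<n\le2X}\mathbf E_g\Big|\sum_m\alpha_g(m)K(n^am^{-b})\Big|^2.$$

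The kernel is fixed on each packet, so we may apply (8) there. Only regular $g$ contribute, and for them $\nu(g)\lesssim1$. Since there are at most $q^i$ packets, we obtain

$$I_{a,b}^2\lesssim\frac1X\max_K\sum_{X<n,m\le2X}|K(n^am^{-b})|^2.\tag{17}$$

Suppose that $X>q^{3/5}$. By Lemma 2.4, the quantity $n^am^{-b}$ takes each value $O(X^2/q+q^{1/2}\mathcal L^9)$ times. The right side of (17) is then $O(X/q+q^{-1/11})$.

Suppose that $X\le q^{3/5}$, so that $F=T_X$. The pointwise bound of Lemma 2.5 shows that the right side of (17) is $O(X\mathcal L^{14}/q)=O(q^{-1/3})$.

In both cases (15) gives part 2. Lemma 3.2 is proved. ∎

### 3.4 Proof of Proposition 3.1

Let $\Omega'$ be the set of $(f,\chi)$ such that $f\otimes\chi$ has level $q^2$. It is Galois-stable, so restriction to $\Omega'$ commutes with $\Pi$. Its complement has measure $O(1/q)$, and there $V\ll q^{1/4+\epsilon}$ by the convexity bound. The complement is therefore negligible.

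Take $Y=\mathcal L^{1/19}$. By (5) and Lemma 2.1, $V$ agrees on $\Omega'$ with

$$V^*=e^{-2\pi/(qY)}+\sum_{X\ge1}e^{-X/(qY)}S_X+\sum_{X\ge1/2}e^{-XY/q}T_X,$$

where each piece has its own weights $w$. It remains to bound $\|\Pi(V^*-1)\|$, which we do by the triangle inequality. The constant term is $1+O(1/q)$, and the other terms contribute as follows.

| Terms | Estimate used | Contribution |
|---|---|---|
| $S_X$, $X\le q^{3/5}$ | Lemma 3.2, part 1 | $\ll\mathcal L^{-1/16}$ |
| $S_X$, $q^{3/5}<X\le q/Y$ | Lemma 3.2, part 2 | $\lesssim Y^{-1/4}+\mathcal L^{-3/2}$ |
| $S_X$, $q/Y<X\le q\mathcal L$ | Lemma 3.2, part 3 | $\lesssim Y^{1/2}\mathcal L^{-3/76}+\mathcal L^{-3/2}$ |
| $T_X$, $X\le q/4$ | Lemma 3.2, part 2 | $\lesssim Y^{-1/4}+\mathcal L^{-3/2}$ |
| $S_X$, $X>q\mathcal L$, and $T_X$, $X>q/4$ | (13) | $\ll\mathcal L^{2}(e^{-\mathcal L/Y}+e^{-Y/4})$ |

The last three rows use the exponential factors in $V^*$. Our choice of $Y$ gives $Y^{-1/4}=Y^{1/2}\mathcal L^{-3/76}=\mathcal L^{-1/76}$. The total is thus $\lesssim\mathcal L^{-1/76}$, which proves the proposition. ∎

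By (6), $\Pi V$ vanishes wherever $V$ does. Proposition 3.1 therefore gives

$$\operatorname{meas}\{(f,\chi)\in\Omega:\ L(f\otimes\chi,1/2)=0\}\lesssim\mathcal L^{-1/38}.\tag{18}$$

## 4 Upper bounds for the analytic rank

### 4.1 Large orders of vanishing

To pass from (18) to the rank, a weak bound for the order of vanishing is enough. We obtain it by the classical combination of a mollifier with Jensen's formula.

**Lemma 4.1** *Every $g\in\mathcal F$ satisfies $r(g)\ll\mathcal L$. For every $f\in\mathcal B_i$, we have $r(f\otimes\chi)\ll\log\mathcal L$ for all $\chi$ outside a proportion $O(\mathcal L^{-2})$.*

*Proof.* The first claim follows from Jensen's formula in the disc $|s-2|\le3$, where $L(g,s)\ll q^{O(1)}$.

For the second, put $\delta=20(\log\mathcal L)/\mathcal L$ and $s_0=\frac12+\delta$, so that $q^\delta=\mathcal L^{20}$. Discard the at most two characters for which $f\otimes\chi$ has level $q$, and let $\mathbf E^*$ be $\mathbf E_\chi$ restricted to the others. Write $L_\chi(s)=L(f\otimes\chi,s)$.

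We use (5) with $Y=1$, and apply orthogonality of characters on intervals of length $q$. This gives $\mathbf E^*|L_\chi(s)|^2\ll\mathcal L^{O(1)}$ for $|s-s_0|\le4\delta$. By subharmonicity,

$$\mathbf E^*\max_{|s-s_0|\le2\delta}|L_\chi(s)|^2\ll\mathcal L^{O(1)}.\tag{19}$$

Let $\mu_f$ be the Dirichlet inverse of $\lambda_f$, so that $|\mu_f|\le\tau$. Put

$$P=\sum_{n\le\sqrt q}\frac{\lambda_f(n)\chi(n)}{n^{s_0}},\qquad M=\sum_{n\le\sqrt q}\frac{\mu_f(n)\chi(n)}{n^{s_0}}.$$

The Dirichlet polynomial $PM-1$ is supported on $\sqrt q<n\le q$, with coefficients bounded by $\tau_4(n)$. Using also $W_{s_0}(y)=1+O(y)$, we find by orthogonality that

$$\mathbf E^*|PM-1|^2\ll q^{-\delta}\mathcal L^{16},\qquad\mathbf E^*|L_\chi(s_0)-P|^2\ll q^{-\delta}\mathcal L^4,\qquad\mathbf E^*|M|^2\ll\mathcal L^4.$$

Hence $\mathbf E^*|L_\chi(s_0)M-1|\ll\mathcal L^{-2}$.

By these bounds, (19) and Markov's inequality, all $\chi$ outside a proportion $O(\mathcal L^{-2})$ satisfy

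$$|L_\chi(s_0)M|\ge\tfrac12,\qquad|M|\le\mathcal L^3,\qquad\max_{|s-s_0|\le2\delta}|L_\chi(s)|\le\mathcal L^{O(1)}.$$

For such $\chi$, Jensen's formula in the disc $|s-s_0|\le2\delta$ gives $2^{r(f\otimes\chi)}\le\mathcal L^{O(1)}$. ∎

### 4.2 Proof of Theorems 1.2 and 1.4

Combining (18) with Lemma 4.1, we get $\mathbf E_f\mathbf E_\chi\,r(f\otimes\chi)\lesssim\mathcal L^{-1/38}$. In particular, for $i=0,1,2$,

$$\sum_{f\in\mathcal B_i}\sum_{\chi\in\mathcal X}r(f\otimes\chi)\ll q^{2+i}\mathcal L^{-1/40}.\tag{20}$$

For $i=0$, the left side is $\operatorname{rank}_a(J_0(q)/\mathbf Q(\zeta_q))$. Adding the case $i=1$ gives $\operatorname{rank}_a(J_1(q)/\mathbf Q(\zeta_q))$. Since $\dim J_0(q)\asymp q$ and $\dim J_1(q)\asymp q^2$, this proves (2) for these two varieties.

Every form in $\mathcal F\setminus\mathcal B_2$ is a twist of a form in $\mathcal B_0\cup\mathcal B_1$, and each twist permutes $\mathcal B_2$. So for any function $h\ge0$ on $\mathcal F$,

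$$\sum_{g\in\mathcal F}h(g)\le\sum_{f\in\mathcal B_0\cup\mathcal B_1}\sum_\chi h(f\otimes\chi)+\frac1{q-1}\sum_{f\in\mathcal B_2}\sum_\chi h(f\otimes\chi).$$

Take $h=|L^\natural-1|^2$. Proposition 3.1 and $|\mathcal F|\asymp q^3$ then give Theorem 1.4.

Take $h=r$. Then (20) gives $\sum_{g\in\mathcal F}r(g)\ll q^3\mathcal L^{-1/40}$, and (1) follows from (3). Finally, each twist permutes $\mathcal F$, so

$$\operatorname{rank}_a(J(q)/\mathbf Q(\zeta_q))\le2(q-1)\sum_{g\in\mathcal F}r(g).$$

This gives the remaining case of (2). ∎

## References

[BFKMMS] V. Blomer, É. Fouvry, E. Kowalski, P. Michel, D. Milićević and W. Sawin, *The second moment theory of families of L-functions*, arXiv:1804.01450.

[Br] A. Brumer, *The rank of $J_0(N)$*, Astérisque 228 (1995), 41–68.

[BT] A. Burungale and Y. Tian, *A rank-zero 2-converse to the Gross–Zagier and Kolyvagin theorem*, arXiv:2611.11566.

[BH] C. Bushnell and G. Henniart, *The local Langlands conjecture for GL(2)*, Springer, 2006.

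[Ch] G. Chinta, *Analytic ranks of elliptic curves over cyclotomic fields*, J. reine angew. Math. 544 (2002), 13–24.

[De1] P. Deligne, *Les constantes des équations fonctionnelles des fonctions L*, Lecture Notes in Math. 349 (1973), 501–597.

[De2] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980), 137–252.

[DFI] W. Duke, J. Friedlander and H. Iwaniec, *Bounds for automorphic L-functions II*, Invent. Math. 115 (1994), 219–239.

[EMS] P. Elliott, C. Moreno and F. Shahidi, *On the absolute value of Ramanujan's τ-function*, Math. Ann. 266 (1984), 507–511.

[FKM] É. Fouvry, E. Kowalski and P. Michel, *Toroidal families and averages of L-functions, I*, arXiv:2303.11664.

[HT] R. Hall and G. Tenenbaum, *Divisors*, Cambridge University Press, 1988.

[HBM] D. R. Heath-Brown and P. Michel, *Exponential decay in the frequency of analytic ranks of automorphic L-functions*, Duke Math. J. 102 (2000), 475–484.

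[Ho] R. Holowinsky, *Sieving for mass equidistribution*, Ann. of Math. 172 (2010), 1499–1516.

[Iw] H. Iwaniec, *Spectral methods of automorphic forms*, 2nd ed., AMS, 2002.

[ILS] H. Iwaniec, W. Luo and P. Sarnak, *Low lying zeros of families of L-functions*, Publ. Math. IHÉS 91 (2000), 55–131.

[Ka] K. Kato, *p-adic Hodge theory and values of zeta functions of modular forms*, Astérisque 295 (2004), 117–290.

[Kz] N. Katz, *Gauss sums, Kloosterman sums, and monodromy groups*, Ann. of Math. Studies 116, 1988.

[KM] E. Kowalski and P. Michel, *Sur le rang de $J_0(q)$*, arXiv preprint, July 1997.

[KMV] E. Kowalski, P. Michel and J. VanderKam, *Non-vanishing of high derivatives of automorphic L-functions at the center of the critical strip*, J. reine angew. Math. 526 (2000), 1–34.

[MV] P. Michel and J. VanderKam, *Simultaneous nonvanishing of twists of automorphic L-functions*, Compositio Math. 134 (2002), 135–191.

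[OA] OpenAI, *Goldfeld's analytic density conjecture and the 2-converse for elliptic curves*, preprint, 2026.

[Ro] D. Rohrlich, *On L-functions of elliptic curves and cyclotomic towers*, Invent. Math. 75 (1984), 409–423.

[Sh] G. Shimura, *On the periods of modular forms*, Math. Ann. 229 (1977), 211–221.

[Sm] A. Smith, *The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture*, arXiv:2503.17619.

[Wa] J.-L. Waldspurger, *Quelques propriétés arithmétiques de certaines formes automorphes sur GL(2)*, Compositio Math. 54 (1985), 121–171.

[Zh] Z. Zhou, *Nonvanishing of the family of $\Gamma_1(q)$-automorphic L-functions at $s=1/2$*, arXiv:2612.47831.
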